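\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\PR}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}

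\title{Degenerations of Calabi--Yau varieties\\ and Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Hulek and Spandaw \cite{HS} considered cycles of elliptic ruled surfaces which are limits of $(1,p)$-polarized abelian surfaces with level structure. They recovered such a cycle, up to a finite ambiguity, from the limit mixed Hodge structure (limit MHS). Behind this lies a general question: do the boundary points given by Hodge theory determine the degenerate varieties given by geometry? We answer it for all projective manifolds with trivial canonical bundle, in every dimension and for every type of monodromy.

Our main result is a Torelli theorem at the boundary. Fix the dimension $n$ and the degree $d$ of the polarization. Then there is a number $M(n,d)$ such that \emph{at most $M(n,d)$ varieties occur as central fibres of minimal degenerations with a given limit MHS} (theorem \ref{T2}). The central fibres may have arbitrary Gorenstein semi-log-canonical singularities. Moreover, the degenerations with a given limit MHS fall into boundedly many classes, and a central fibre of one member of a class is a central fibre of every member. We deduce this from a statement to all orders: up to bounded ambiguity, \emph{the periods to order $k$ determine the minimal models modulo $t^k$} (theorem \ref{T1}). Some ambiguity is unavoidable, since the global Torelli theorem already fails for smooth Calabi--Yau threefolds.

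For abelian varieties \cite{Al} and K3 surfaces \cite{FS,AE} the relation between periods and degenerate fibres is well understood. That work rests on a global Torelli theorem and on explicit descriptions of the fibres, and neither is available in general. On the Hodge-theoretic side, period maps have been completed by nilpotent orbits \cite{KU,DT}. Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} constructed a Baily--Borel compactification of Calabi--Yau moduli. They remark that its boundary records, up to finite ambiguity, the crepant birational class of a minimal log canonical centre. This is a single stratum of the fibre, and for a maximal degeneration it is a point. We know of no earlier result which recovers the whole fibre in general.

The key step is an integral form of the infinitesimal Torelli theorem (proposition \ref{integral}). Near a degenerate fibre, it bounds motion in the Hilbert scheme, modulo projective transformations, by the Higgs field measured in Deligne's canonical extension. As in the classical infinitesimal Torelli theorem and its logarithmic and singular versions (cf.\ \cite{KN,Am}), the underlying mechanism is duality combined with the volume form. We never need to know what the central fibre looks like, or that its deformations are unobstructed.

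Section \ref{S2} fixes the notation and bounds the number of central fibres of a single degeneration. The estimate on the Hilbert scheme is proved and integrated along paths in section \ref{S3}. In section \ref{S4} we use reduction theory and o-minimality, following \cite{BKT}, to join degenerations with close periods by short paths. The theorems follow in section \ref{S5}.

\section{Preliminaries on degenerations}\label{S2}

\subsection{Minimal models}

A \emph{Calabi--Yau manifold} is a smooth, geometrically connected projective variety of dimension $n\ge1$ with trivial canonical bundle. Abelian varieties and projective hyperk\"ahler manifolds are included. A \emph{degenerate Calabi--Yau variety} is a connected complex projective scheme $X_0$ which is Gorenstein and semi-log-canonical (slc), with $\omega_{X_0}\cong\cO_{X_0}$. It may be reducible, and it may be smooth.

Let $\OO=\bigcup_e\C\{t^{1/e}\}$ be the ring of convergent Puiseux series. Its quotient field $\KK$ is algebraically closed. Working over $\OO$ amounts to working over a small disk and allowing finite base change. We evaluate Puiseux series at small real $t>0$, taking $t^{1/e}>0$.

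\begin{dfn}
A \emph{polarized degeneration} of dimension $n$ and degree $d$ is an $n$-dimensional Calabi--Yau manifold $X$ over $\KK$ with an ample line bundle $L$ such that $L^n=d$. A \emph{minimal model} of $(X,L)$ is a flat projective scheme $\cX$ over $\OO$ with an ample line bundle $\cL$ and an identification of the generic fibre with $(X,L)$, such that the central fibre $X_0$ is a degenerate Calabi--Yau variety.
\end{dfn}

Examples are the polarized families of \cite{HS}, projective Kulikov models, and the limits supplied by the minimal model program after passing to a power of $L$ (see \cite{KX}). We use the same terminology over a discrete valuation ring $R$ which is either $\C\{t^{1/e}\}$ or a local ring of a smooth complex curve. The following facts are known.

\begin{enumerate}
\item[(A)] Let $L_0$ be an ample line bundle on a degenerate Calabi--Yau variety $X_0$ of dimension $n$. Then $H^i(L_0)=0$ for $i>0$, and dually $H^i(L_0^{-1})=0$ for $i<n$ \cite{F1}. There is a number $m_0=m_0(n)$ such that $L_0^{m_0}$ is very ample \cite[corollary 1.4]{F2}.
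\item[(B)] Slc singularities are Du Bois \cite[chapter 6]{K1}. Hence in a flat projective family $f$ with slc fibres the sheaves $R^if_*\cO$ are locally free and commute with base change \cite{DJ}. If the fibres are Gorenstein, the same holds for $f_*\omega_f$ by duality, so a nowhere vanishing section of $\omega_f$ on one fibre extends to the nearby fibres. Being Gorenstein and slc is an open condition \cite[chapters 2 and 4]{K2}. Therefore so is being a degenerate Calabi--Yau variety.
\item[(C)] A minimal model $\cX$ over $R$ is normal, $\omega_{\cX/R}$ is trivial by (B), and $(\cX,X_0)$ is log canonical by inversion of adjunction \cite[2.3]{K2}.
\end{enumerate}

\subsection{The central fibres of a fixed degeneration}\label{S22}

The proof of the next lemma is the standard argument behind the essential skeleton (cf.\ \cite{NX}). Part (ii) is a form of the Matsusaka--Mumford theorem.

\begin{lem}\label{lattice}
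Let $(X,L)$ be a polarized Calabi--Yau manifold over the quotient field of $R$. For each minimal model $(\cX,\cL)$ over $R$ consider the lattice $H^0(\cX,\cL)\subset H^0(X,L)$.

\noindent{\rm(i)} Only countably many lattices occur.

\noindent{\rm(ii)} If one of the minimal models is smooth over $R$, all these lattices are scalar multiples of each other.
\end{lem}

\begin{proof}
Fix a regular projective model $\cY$ whose central fibre $Y_0$ has simple normal crossing support. In case (ii) take the smooth model. Let $\Omega$ generate $\omega_{\cX/R}$, regard it as a rational section of $\omega_{\cY/R}$, and put $\Delta=Y_0-\operatorname{div}\Omega$. Then $\Delta$ is supported on $Y_0$, and the pairs $(\cY,\Delta)$ and $(\cX,X_0)$ have the same discrepancies. By (C) the coefficients of $\Delta$ are at most $1$, and the components $E_i$ of $X_0$ are log canonical places of $(\cY,\Delta)$. Such places are monomial valuations along strata of $Y_0$. They form a countable set, which in case (ii) consists of $Y_0$ alone.

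Fix $0\ne\sigma_0\in H^0(X,L)$, and let $a_i\in\Z$ be its order along $E_i$ as a rational section of $\cL$. Since $\cX$ is normal,
\[
H^0(\cX,\cL)=\{\sigma\in H^0(X,L):\operatorname{ord}_{E_i}(\sigma/\sigma_0)\ge-a_i\text{ for all }i\}.
\]
Both statements follow.
\end{proof}

Suppose that $L$ is very ample, with $h^0(L)=r+1$. Let $H$ be the Hilbert scheme of subschemes of $\PR^r$ with the Hilbert polynomial of $(X,L)$. We fix a Pl\"ucker embedding of $H$ in a projective space $\Pi$. By (A) and (B), the degenerate Calabi--Yau varieties for which $H^0(\PR^r,\cO(1))\to H^0(X_0,\cO(1))$ is bijective form an open subset $U\subset H$.

The bases of $H^0(X,L)$ define a $\GL_{r+1}(\KK)$-orbit in $H(\KK)=H(\OO)$. Let $\cM(X,L)$ be the set of points of this orbit whose reduction lies in $U$. These are the minimal models of $(X,L)$ with $\cL$ very ample, embedded by a basis of $H^0(\cX,\cL)$. We denote its images by
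\[
\cM_k(X,L)\subset H(\OO/t^k)\quad(k\in\Q_{>0}),\qquad \cM_0(X,L)\subset U(\C).
\]

\begin{pro}\label{count}
The number of $\GL_{r+1}(\C)$-orbits in $\cM_0(X,L)$ is finite, and it is bounded by a constant depending only on $H$.
\end{pro}

\begin{proof}
Every minimal model is defined over some $\C\{t^{1/e}\}$, and two bases of the same lattice give projectively equivalent central fibres. By lemma \ref{lattice}(i) there are only countably many orbits.

Let $Z\subset\Pi_\KK$ be the closure of the orbit of $X$. It is the closure of the image of the projective space of matrices under a rational map given by forms of a fixed degree. So $\deg Z$ is bounded in terms of $H$. The specialization $Z_0$ of $Z$ is an effective cycle in $\Pi$ of the same dimension and degree. Its support is the set of reductions of the $\KK$-points of any dense open subset of $Z$. Hence $\cM_0(X,L)=|Z_0|\cap U$, where $Z_0$ belongs to a fixed finite union of Chow varieties.

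By Rosenlicht's theorem and noetherian induction, $U$ is a finite disjoint union of invariant locally closed subsets $U_i$ with geometric quotients $q_i$. As $Z_0$ ranges over the Chow varieties, the sets $q_i(|Z_0|\cap U_i)$ form a constructible family. A countable constructible set is finite, and the finite members of a constructible family have bounded cardinality.
\end{proof}

\subsection{Periods}\label{S23}

Let $(X,L)$ be a polarized degeneration. Let $V$ be the primitive part of $H^n(X_t,\Z)/\text{torsion}$ for small $t>0$, and let $Q$ be the cup product. These do not change if $L$ is replaced by a power. Let $D$ be the period domain, with the distance $\dist_D$ of an $\Aut(V_\R,Q)$-invariant metric, and let $\check D$ be its compact dual. We write
\[
t=e^{-2\pi y},
\]
and let $F(y)\in D$ be the Hodge filtration of $X_t$. A function of $y$ is called \emph{small of order $k$} if it is $O(y^ae^{-2\pi ky})$ for some $a$, as $y\to\infty$.

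\begin{dfn}\label{agree}
Let $k\in\Q_{>0}$. The periods of two polarized degenerations \emph{agree to order $k$} if there is an isometry $g\colon(V,Q)\to(V',Q')$ such that $\dist_{D'}(F'(y),gF(y))$ is small of order $k$.
\end{dfn}

For a suitable $e$, the variety $X$ is defined over $\C\{t^{1/e}\}[t^{-1}]$ and has unipotent monodromy $\exp(eN)$. Put $F_\infty=\lim\exp(-iyN)F(y)$. By the \emph{limit MHS} we mean the quadruple $(V,Q,N,F_\infty)$ up to isomorphism; the weight filtration is determined by $N$. By the nilpotent orbit theorem \cite[4.9]{Sch}, $\dist_D(F(y),\exp(iyN)F_\infty)$ is small of order $1/e$. Hence the periods of two degenerations with the same limit MHS agree to some positive order.

Period maps are distance decreasing for a multiple of the Poincar\'e metric \cite[\S3]{Sch}. So $\dist_D(F(y),F(y_0))=O(\log y)$, and we can write
\begin{equation}\label{growth}
F(y)=u(y)F(y_0),\qquad u(y)\in\Aut(V_\R,Q),\qquad\|u(y)^{\pm1}\|=O(y^a)
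\end{equation}
for some $a$. In particular, in definition \ref{agree} the distance from $F'(y)$ to $gF(y)$ is also small of order $k$ for any Riemannian metric on the compact dual.

\subsection{Standard families}

A \emph{standard family} is a smooth projective family $f$ of Calabi--Yau manifolds $X_b$ over a smooth connected variety $B$, together with a relatively very ample line bundle $L$ and a smooth projective compactification $\bar B$. We require that $\bar B\setminus B$ is a simple normal crossing divisor, around which $R^nf_*\Q$ has unipotent monodromy. Every point $\gamma\in B(\KK)$ defines a polarized degeneration $(X_\gamma,L_\gamma)$.

\begin{lem}\label{families}
Given $n$ and $d$, there are finitely many standard families such that, for every polarized degeneration $(X,L)$ of dimension $n$ and degree $d$, the pair $(X,L^{m_0})$ is isomorphic to some $(X_\gamma,L_\gamma)$.
\end{lem}

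\begin{proof}
The bundle $L^{m_0}$ embeds $X$ with degree $m_0^nd$ in a projective space of dimension less than $m_0^nd+n$. Such smooth varieties have only finitely many Hilbert polynomials. Stratify the loci of Calabi--Yau manifolds in these Hilbert schemes into smooth connected varieties. Pass to finite \'etale covers on which the monodromy of $H^n(X_b,\Z)/\text{torsion}$ is trivial modulo $3$, and compactify. The local monodromies are quasi-unipotent and trivial modulo $3$, hence unipotent. Since $\KK$ is algebraically closed, $\KK$-points lift to the covers.
\end{proof}

We fix a standard family until the end of section \ref{S4}. Let $\bar{\mathcal V}$ be Deligne's canonical extension to $\bar B$ of the primitive cohomology bundle in degree $n$. The Hodge bundles extend to subbundles of $\bar{\mathcal V}$. Put
\[
\cE=\mathcal Hom(\Gr_F^1\bar{\mathcal V},\Gr_F^0\bar{\mathcal V}),
\]
and let $\kappa\colon T_B\to\cE|_B$ be the corresponding component of the Higgs field. It is given by cup product with the Kodaira--Spencer class.

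We choose a smooth hermitian metric on $\cE$ over all of $\bar B$. It is essential that we use this metric and not the Hodge metric. By a \emph{path} we mean a continuous map from $[0,1]$ which is $C^1$ outside a finite set. Define a pseudodistance on $B$ by
\[
\delta(b,b')=\inf_\beta\int_0^1\|\kappa(\beta'(\sigma))\|\,d\sigma,
\]
where $\beta$ runs over the paths in $B$ from $b$ to $b'$.

\section{The Hilbert scheme near $X_0$}\label{S3}

Here we show that degenerations which are close for $\delta$ have congruent minimal models (corollary \ref{congruence}).

\subsection{The infinitesimal Torelli theorem over $R$}

For a smooth variety $X\subset\PR^r$ with normal bundle $\cN_X$, let $\mathfrak o_X\subset H^0(\cN_X)$ be the image of $\mathfrak{pgl}_{r+1}$. This is the tangent space to the orbit of $X$ in the Hilbert scheme.

\begin{lem}\label{orbit}
Let $X\subset\PR^r$ be a Calabi--Yau manifold over a field of characteristic zero, embedded by a complete linear system. Then $\mathfrak{pgl}_{r+1}\to\mathfrak o_X$ is bijective, and $\mathfrak o_X$ is the image of $H^0(T_{\PR^r}|_X)\to H^0(\cN_X)$.
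\end{lem}

\begin{proof}
The Euler sequence gives an exact sequence
\[
0\longrightarrow\mathfrak{pgl}_{r+1}\longrightarrow H^0(T_{\PR^r}|_X)\longrightarrow H^1(\cO_X).
\]
On the subspace $H^0(T_X)$ the last map is contraction with the hyperplane class. A volume form identifies it with the Lefschetz map $H^0(\Omega_X^{n-1})\to H^1(\Omega_X^n)$, which is bijective. Hence $H^0(T_{\PR^r}|_X)=\mathfrak{pgl}_{r+1}\oplus H^0(T_X)$. The second summand is the kernel of the map to $H^0(\cN_X)$.
\end{proof}

Let $R$ be a local ring of a smooth complex curve, with quotient field $K$. Let $\cX\subset\PR^r_R$ be an $R$-point of $U$ with smooth generic fibre $X$ and ideal sheaf $I$. Suppose that $\pi\colon\cY\to\cX$ is a projective morphism which is an isomorphism on generic fibres, with $\cY$ semistable over $R$.

\begin{pro}\label{integral}
Let $v\in H^0(\cN_X)$, with Kodaira--Spencer class $\rho(v)\in H^1(T_X)$. Assume that cup product with $\rho(v)$ maps the lattice
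\[
H^{n-1}(\cY,\Omega^1_{\cY/R}(\log Y_0))\subset H^{n-1}(X,\Omega^1_X)
\]
into the lattice $H^n(\cY,\cO_\cY)\subset H^n(X,\cO_X)$. Then
\[
v\in\Hom(I/I^2,\cO_\cX)+\mathfrak o_X .
\]
\end{pro}

\begin{proof}
Let $\Omega$ generate $\omega_{\cX/R}$. Define $\tau\colon H^n(X,\cO_X)\to K$ by $\tau(\alpha)=\operatorname{tr}(\alpha\Omega)$. Since $(\cX,X_0)$ is log canonical and $Y_0$ is reduced, $\pi^*\Omega$ is a regular section of $\omega_{\cY/R}$. Hence
\begin{equation}\label{trace}
\tau\bigl(H^n(\cY,\cO_\cY)\bigr)\subset R.
\end{equation}
For every coherent sheaf $\mathcal F$ on $\cX$, Grothendieck duality gives an isomorphism
\begin{equation}\label{duality}
\Hom(\mathcal F,\cO_\cX)\longrightarrow\Hom_R(H^n(\cX,\mathcal F),R),\qquad w\longmapsto\tau\circ H^n(w),
\end{equation}
which becomes Serre duality over $K$. Put $\cC=I/I^2$ and $\cW=\Omega^1_{\PR^r_R/R}|_\cX$. Let $A$ be the kernel of the map $H^n(\cX,\cC)\to H^n(\cX,\cW)$ induced by the differential. The vector $v$ defines an $R$-linear map
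\[
\lambda=\tau\circ H^n(v)\colon H^n(\cX,\cC)\longrightarrow K.
\]

We first show that $\lambda(A)\subset R$. An element $z\in A$ lifts to the hypercohomology $\mathbb H^{n-1}$ of the complex $[\cC\to\cW]$, placed in degrees $-1$ and $0$. This complex maps to $\Omega^1_{\cX/R}$, and the map is a quasi-isomorphism on $X$. We obtain a class $\eta\in H^{n-1}(\cX,\Omega^1_{\cX/R})$ with $\partial(\eta|_X)=\pm z|_X$, where $\partial$ is the connecting map of the conormal sequence of $X$. Since $\rho(v)$ is the push-out of that sequence by $v$,
\[
\lambda(z)=\pm\tau\bigl(\rho(v)\cup\eta|_X\bigr).
\]
Now $\pi^*\eta$ defines a class in $H^{n-1}(\cY,\Omega^1_{\cY/R}(\log Y_0))$. So the hypothesis and (\ref{trace}) give $\lambda(z)\in R$.

Next we show that $A$ is a direct summand of $H^n(\cX,\cC)$. By (A) we have $H^{n-1}(\cO_\cX(-1))=0$, and $H^n(\cO_\cX(-1))$ is free. The Euler sequence therefore gives an exact sequence
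\[
0\longrightarrow H^{n-1}(\cO_\cX)\longrightarrow H^n(\cW)\longrightarrow H^n(\cO_\cX(-1))^{\oplus(r+1)}.
\]
Its first term is free by (B). Hence $H^n(\cW)$ is free, and so is its submodule $H^n(\cC)/A$.

It follows that $\lambda|_A$ extends to a map $H^n(\cX,\cC)\to R$. By (\ref{duality}) this map comes from some $w\in\Hom(\cC,\cO_\cX)$. The linear form attached to $v-w$ vanishes on $A\otimes K$, so it factors through $H^n(X,\cW|_X)$. By Serre duality, $v-w$ lies in the image of $H^0(T_{\PR^r}|_X)$. This image is $\mathfrak o_X$ by lemma \ref{orbit}.
\end{proof}

\subsection{Lifting tangent vectors}

Fix $m\ge1$. Let $P\to B$ be the bundle whose fibre $P_b$ consists of the bases of $H^0(X_b,L_b^m)$ up to a common scalar. With $U\subset H\subset\Pi$ as in \S\ref{S22} for the polarization $L^m$, we have a morphism
\[
\varphi\colon P\longrightarrow U.
\]
We embed $\Pi$ in the Euclidean space of hermitian matrices by sending a line to its orthogonal projector. We use the induced norm on $T_\Pi$, and write $\dist$ for the Euclidean distance.

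\begin{pro}\label{lift}
For every compact set $C\subset U(\C)$ there is a constant $c$ with the following property. If $p\in P_b$ and $\varphi(p)\in C$, then every $\xi\in T_bB$ has a lift $\tilde\xi\in T_pP$ with
\[
\|d\varphi(\tilde\xi)\|\le c\,\|\kappa(\xi)\|.
\]
\end{pro}

\begin{proof}
The image $\mathfrak o_p\subset T_{\varphi(p)}\Pi$ of the vertical tangent space at $p$ has constant dimension by lemma \ref{orbit}. So $p\mapsto\mathfrak o_p$ is a morphism from $P$ to a Grassmann bundle $\mathbb G$ of $T_\Pi$. Let $\cQ$ be the universal quotient bundle on $\mathbb G$, with the quotient metric. The class $\nu(p,\xi)$ of $d\varphi(\tilde\xi)$ in $\cQ$ does not depend on the lift. We have to show that $\|\nu\|\le c\|\kappa\|$ when $\varphi(p)\in C$.

On the set of pairs $(p,\xi)$ with $\nu\ne0$, consider the morphism
\[
(p,\xi)\longmapsto[\kappa(\xi):\nu(p,\xi)]
\]
to the bundle of lines in $\cE\oplus\cQ$ over $\bar B\times\mathbb G$. The target is compact. If the estimate fails, the closure of the image contains a point of the form $[0:\nu_0]$ lying over $C$. The image is constructible, so this point can be reached along an algebraic curve.

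Thus there are a local ring $R$ of a smooth curve and a $K$-point $(p,\xi)$ which specializes to $[0:\nu_0]$. In particular we have an $R$-point of $\bar B$ and an $R$-point $\cX$ of $U$. After a finite base change, $\cX$ has a semistable modification $\cY$ as in proposition \ref{integral}. Since the limit is $[0:\nu_0]$, we can multiply $\xi$ by a power of a uniformizer so that $\kappa(\xi)$ is regular and $\nu(p,\xi)$ has a pole.

Put $v=d\varphi(\tilde\xi)\in H^0(\cN_X)$ for some lift $\tilde\xi$. Then $\rho(v)$ is the Kodaira--Spencer class of $\xi$. The monodromy is unipotent, so the canonical extension commutes with pull-back to $R$. By Steenbrink \cite{St}, the two lattices in proposition \ref{integral} are $\Gr_F^1$ and $\Gr_F^0$ of the canonical extension of $H^n$. This extension is the direct sum of its primitive and non-primitive parts. Cup product with $\rho(v)$, from $\Gr^1_F$ to $\Gr_F^0$, is $\kappa(\xi)$ on the first summand. It is zero on the second, for which $\Gr_F^0=0$. So the hypothesis of proposition \ref{integral} holds.

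Modulo $\mathfrak o_X$, the vector $v$ is therefore an element of $\Hom(I/I^2,\cO_\cX)$. Such an element is an $R[\epsilon]$-point of $H$, so it gives a regular section of $T_\Pi$ over $R$. Hence $\nu(p,\xi)$ is regular, a contradiction.
\end{proof}

\subsection{Lifting paths}

\begin{pro}\label{lipschitz}
For every $h_0\in U(\C)$ there are $\varepsilon,c>0$ such that, for all $h\in H(\C)$ with $\dist(h,h_0)\le\varepsilon$, the function
\[
u_h(b)=\min\{\varepsilon,\ \dist(h,\varphi(P_b))\}
\]
satisfies $|u_h(b)-u_h(b')|\le c\,\delta(b,b')$ for all $b,b'\in B$.
\end{pro}

\begin{proof}
Choose $\varepsilon$ so that the closed ball $C\subset H(\C)$ of radius $2\varepsilon$ around $h_0$ lies in $U$. Let $c$ be the constant of proposition \ref{lift}.

The morphism $P\to B\times U$ is proper. Indeed, a $K$-point of $P$ lying over an $R$-point of $B\times U$ identifies the generic fibres of two minimal models, one of which is smooth. By lemma \ref{lattice}(ii) it extends to an $R$-point of $P$.

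By properness, $u_h$ is lower semicontinuous, and the distance is attained whenever $u_h(b)<\varepsilon$. It is also upper semicontinuous, because $P\to B$ has a local section through every point.

Let $\beta$ be a path in $B$ which is $C^1$ near $\sigma$, and put $b=\beta(\sigma)$ and $\xi=\beta'(\sigma)$. Suppose that $u_h(b)<\varepsilon$. Choose $p\in P_b$ at which the distance is attained, so that $\varphi(p)\in C$. Lift $\beta$ locally to a curve through $p$ with the velocity $\tilde\xi$ of proposition \ref{lift}. This shows that the upper right Dini derivative of $u_h\circ\beta$ at $\sigma$ is at most $c\|\kappa(\xi)\|$. The same is trivially true if $u_h(b)=\varepsilon$. Since $u_h\circ\beta$ is continuous, the inequality can be integrated. Reversing the path gives the bound for the absolute value.
\end{proof}

\begin{cor}\label{congruence}
Let $\gamma,\gamma'\in B(\KK)$ and $k\in\Q_{>0}$. Assume that for some $a$
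\[
\delta(\gamma(t),\gamma'(t))\le t^k|\log t|^a
\]
for a sequence of positive numbers $t$ tending to $0$. Then for all $m\ge1$
\[
\cM_k(X_\gamma,L_\gamma^m)=\cM_k(X_{\gamma'},L_{\gamma'}^m).
\]
\end{cor}

\begin{proof}
Let $h\in\cM(X_\gamma,L_\gamma^m)$, and let $h'\in H(\KK)$ be given by any basis of $H^0(X_{\gamma'},L^m_{\gamma'})$. For small $t>0$ put
\[
\mu(t)=\inf\{\dist(h(t),g\cdot h'(t)):g\in\GL_{r+1}(\C)\}.
\]
Apply proposition \ref{lipschitz} with $h_0=h(0)$. Since $u_{h(t)}(\gamma(t))=0$, we get $\mu(t)\le c\,t^k|\log t|^a$ for almost all members of the sequence.

The function $\mu$ is globally subanalytic, that is, definable in $\R_{\rm an}$. Near $0$, such a function is given by a convergent Puiseux series \cite{DM}. Hence $\mu(t)=O(t^k)$. By definable choice there is a globally subanalytic function $g(t)\in\GL_{r+1}(\C)$ with
\[
\dist(h(t),g(t)\cdot h'(t))=O(t^k).
\]
Its entries are convergent Puiseux series, so $g\in\GL_{r+1}(\KK)$. The point $g\cdot h'$ is congruent to $h$ modulo $t^k$. In particular its reduction lies in $U$, so it belongs to $\cM(X_{\gamma'},L_{\gamma'}^m)$. This proves one inclusion, and the other follows by symmetry.
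\end{proof}

\section{Variation of Hodge structure}\label{S4}

We now show that, up to bounded ambiguity, degenerations with close periods satisfy the hypothesis of corollary \ref{congruence}.

\subsection{Boundary charts}

Cover $\bar B$ by finitely many open unit polydisks with coordinates $(s,w)$, which extend to a neighbourhood of the closed polydisk and in which $\bar B\setminus B$ is given by $s_1\cdots s_q=0$. We allow $q=0$. Fix one of these charts, put $s_j=e^{2\pi iz_j}$, and let
\[
S=\{(z,w):|\operatorname{Re}z_j|\le1,\ \operatorname{Im}z_j\ge0,\ |w_l|\le1\}.
\]
By the nilpotent orbit theorem \cite[4.12]{Sch}, the lifted period map $\Phi\colon S\to D$ has the form
\begin{equation}\label{orbitthm}
\Phi(z,w)=\exp\Bigl(\sum z_jN_j\Bigr)\,\psi(s,w),
\end{equation}
where $\psi$ is a holomorphic map from a neighbourhood of the closed polydisk to $\check D$.

We embed $\check D$ as a real algebraic submanifold of a Euclidean space, and use the Euclidean norm. In the trivialization of $\bar{\mathcal V}$ given by $\exp(\sum z_jN_j)$, the Hodge filtration is $\psi$. The Higgs field in the direction $\xi$ is then the image of $d\Phi(\xi)$ under $\exp(-\sum z_jN_j)$. The entries of this matrix and of its inverse are polynomials in $z$. Hence there are constants $c,a$ such that on $S$
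\begin{equation}\label{higgs}
\|\kappa(\xi)\|\le c\,(1+|z|)^a\,\|d\Phi(\xi)\|.
\end{equation}

We say that $\gamma\in B(\KK)$ \emph{belongs to the chart} if its limit $\gamma(0)\in\bar B$ lies in the open polydisk. For large $y$, the curve $\gamma(e^{-2\pi y})$ then lifts to a curve $\tilde\gamma(y)$ in $S$ with $|z|=O(y)$. We fix such a lift. It identifies the lattice of $X_\gamma$ with the lattice $V$ of the chart, and the curve $F(y)$ of \S\ref{S23} with
\[
F_\gamma(y)=\Phi(\tilde\gamma(y)).
\]

\subsection{The isometries}

Let $(e_i)$ be an ordered basis of $V_\Q$ and let $c\ge1$. A positive definite symmetric form $h$ with matrix $h_{ij}=h(e_i,e_j)$ is called \emph{$(e,c)$-reduced} if
\[
|h_{ij}|\le c\,h_{ii}\ \text{ for all }i,j,\qquad h_{ii}\le c\,h_{jj}\ \text{ for }i<j,\qquad\prod_i h_{ii}\le c\det(h_{ij}).
\]
We need two results from reduction theory.

\begin{enumerate}
\item[(D)] There are a constant $c$ and finitely many bases $e$ such that, at every point of $S$, the Hodge form is $(e,c)$-reduced for one of these bases \cite[theorem 1.5 and its proof]{BKT}. (Treat the $w_l$ as boundary coordinates with trivial monodromy, and pass to $w_l=0$ by continuity.)
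\item[(E)] Given $e,e'$ and $c$, only finitely many automorphisms of the lattice $V$ carry some $(e,c)$-reduced form to an $(e',c)$-reduced form. This is the Siegel property \cite[\S4]{Bo}.
\end{enumerate}

\begin{lem}\label{siegel}
There is a finite set $\Gamma_0\subset\Aut(V,Q)$, depending only on the chart, with the following property. If $\gamma,\gamma'$ belong to the chart, $g\in\Aut(V,Q)$, and $\dist_D(F_{\gamma'}(y),gF_\gamma(y))$ is small of some positive order, then $g\in\Gamma_0$.
\end{lem}

\begin{proof}
Let $h$, $h'$ and $h''$ be the Hodge forms of $F_\gamma(y)$, $F_{\gamma'}(y)$ and $gF_\gamma(y)$. Then $g$ carries $h$ to $h''$. By (D), $h$ is $(e,c)$-reduced and $h'$ is $(e',c)$-reduced, for bases $e,e'$ from a fixed finite list. Since the metric on $D$ is invariant, we have in the basis $e'$
\[
|h''_{ij}-h'_{ij}|\le\epsilon(y)\,(h'_{ii}h'_{jj})^{1/2},
\]
where $\epsilon(y)$ decays exponentially. By (\ref{growth}) the ratios $h'_{jj}/h'_{ii}$ grow at most polynomially. So $h''$ is $(e',2c)$-reduced for large $y$. Now apply (E).
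\end{proof}

\subsection{Short paths}

For $F\in\check D$ and $\varepsilon,T>0$ put
\[
S(F,\varepsilon,T)=\{(z,w)\in S:\ |z|\le T,\ \|\Phi(z,w)-F\|\le\varepsilon\}.
\]

\begin{lem}\label{ominimal}
There are constants $M_0,c,a$, depending only on the chart, such that every set $S(F,\varepsilon,T)$ has at most $M_0$ connected components, and the images $b,b'\in B$ of two points of one component satisfy
\[
\delta(b,b')\le c\,(1+T)^a\,\varepsilon.
\]
\end{lem}

\begin{proof}
By (\ref{orbitthm}), the map $\Phi$ is definable in the o-minimal structure $\R_{\rm an,exp}$. So the sets $S(F,\varepsilon,T)$ form a definable family. We use the standard properties of such families \cite{vdD,DM}.

By the trivialization and triangulation theorems, the parameter space is a finite union of definable sets, over each of which the family is definably homeomorphic to a product with a fixed compact polyhedron. This bounds the number of components. Two points of one component of a polyhedron can be joined by going straight to vertices and following one of finitely many fixed edge paths. We thus get a single definable family of paths which joins, inside $S(F,\varepsilon,T)$, any two points of one component.

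By cell decomposition there is a number $n_0$ such that, for every path $\beta$ of this family, $[0,1]$ splits into finitely many points and at most $n_0$ open intervals on which $\beta$ is $C^1$ and each Euclidean coordinate of $\Phi\circ\beta$ is monotone. On each interval such a coordinate varies by at most $2\varepsilon$. Hence the length of $\Phi\circ\beta$ is at most a constant times $\varepsilon$. The estimate now follows from (\ref{higgs}).
\end{proof}

\begin{pro}\label{pigeon}
There is a number $M_B$, depending only on the standard family, with the following property. Let $k\in\Q_{>0}$. Among any $M_B+1$ points of $B(\KK)$ whose periods pairwise agree to order $k$, there are two, $\gamma$ and $\gamma'$, such that
\[
\cM_k(X_\gamma,L_\gamma^m)=\cM_k(X_{\gamma'},L_{\gamma'}^m)\qquad\text{for all }m\ge1.
\]
\end{pro}

\begin{proof}
Let $M_B$ be the sum of the numbers $|\Gamma_0|\,M_0$ over all charts. Then for some chart, more than $|\Gamma_0|\,M_0$ of the given points belong to it. Call them $\gamma_1,\gamma_2,\dots$. There are isometries $g_i$ such that $\dist_D(F_{\gamma_i}(y),g_iF_{\gamma_1}(y))$ is small of order $k$. By lemma \ref{siegel}, at least $M_0+1$ of the $g_i$ are equal to the same element $g$.

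By (\ref{growth}) the corresponding Euclidean distances are also small of order $k$. So for a suitable $a$ and all large $y$, these $M_0+1$ points $\tilde\gamma_i(y)$ lie in
\[
S\bigl(gF_{\gamma_1}(y),\ y^ae^{-2\pi ky},\ y^2\bigr).
\]
Two of them lie in the same component, and some fixed pair $\gamma,\gamma'$ does so for a sequence of values $y\to\infty$. By lemma \ref{ominimal} this pair satisfies the hypothesis of corollary \ref{congruence}.
\end{proof}

\section{A finiteness result}\label{S5}

We can now state and prove the two Torelli theorems.

\begin{thm}\label{T1}
For all $n,d\ge1$ there is a number $M_1(n,d)$ with the following property. Let $k\in\Q_{>0}$. Any set of polarized degenerations of dimension $n$ and degree $d$ whose periods pairwise agree to order $k$ can be divided into at most $M_1(n,d)$ classes, such that the following holds for $(X,L)$ and $(X',L')$ in the same class. For every $m\ge1$ and every minimal model $(\cX,\cL)$ of $(X,L^m)$ there is a minimal model $(\cX',\cL')$ of $(X',L'^{\,mm_0})$ with
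\[
(\cX,\cL^{m_0})\otimes\OO/t^k\ \cong\ (\cX',\cL')\otimes\OO/t^k .
\]
\end{thm}

\begin{proof}
Let $M_1$ be the sum of the numbers $M_B$ over the families of lemma \ref{families}. To each degeneration assign one of these families and a point $\gamma$ representing $(X,L^{m_0})$. Call two degenerations equivalent if they are assigned to the same family and
\begin{equation}\label{equiv}
\cM_k(X,L^{mm_0})=\cM_k(X',L'^{\,mm_0})\qquad\text{for all }m\ge1.
\end{equation}
By proposition \ref{pigeon} there are at most $M_1$ classes.

If $(\cX,\cL)$ is a minimal model of $(X,L^m)$, then by (A) a basis of $H^0(\cX,\cL^{m_0})$ embeds $\cX$ and defines a point of $\cM(X,L^{mm_0})$. By (\ref{equiv}) it is congruent modulo $t^k$ to a point of $\cM(X',L'^{\,mm_0})$. This point is the required model.
\end{proof}

\begin{thm}\label{T2}
For all $n,d\ge1$ there is a number $M(n,d)$ with the following property. Consider all polarized degenerations $(X,L)$ of dimension $n$ and degree $d$ with a given limit MHS.
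\begin{enumerate}
\item The central fibres of all their minimal models belong to at most $M(n,d)$ isomorphism classes.
\item These degenerations can be divided into at most $M(n,d)$ classes, such that the following holds for $(X,L)$ and $(X',L')$ in the same class. A variety is the central fibre of a minimal model of some $(X,L^m)$ if and only if it is the central fibre of a minimal model of some $(X',L'^{\,m'})$.
\end{enumerate}
\end{thm}

\begin{proof}
Define an equivalence relation as in the previous proof, with $k=0$ in (\ref{equiv}). Take any $M_B+1$ of the degenerations assigned to the family $B$. By \S\ref{S23} their periods pairwise agree to some common order $k>0$. By proposition \ref{pigeon} two of them satisfy (\ref{equiv}) for this $k$, hence also for $k=0$. So there are at most $M_1$ classes. As before, (A) now gives the second statement.

The central fibre of a minimal model of $(X,L)$ is represented by a point of $\cM_0(X,L^{m_0})$, and this set depends only on the class. Only finitely many Hilbert schemes are involved. By proposition \ref{count}, the number of orbits in $\cM_0(X,L^{m_0})$ is therefore at most some $M_2(n,d)\ge1$. Both statements hold with $M=M_1M_2$.
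\end{proof}

\begin{rem}
A substitution $t\mapsto e^{2\pi i\alpha}t^q$, with $\alpha\in\C$ and $q\in\Q_{>0}$, replaces $(N,F_\infty)$ by $(qN,\exp(\alpha N)F_\infty)$. It does not change the central fibres. So in theorem \ref{T2} it suffices to fix the nilpotent orbit $(\Q_{>0}N,\exp(\C N)F_\infty)$ up to $\Aut(V,Q)$. This is a boundary point in the sense of Kato and Usui \cite{KU}.
\end{rem}

\begin{rem}
One cannot take $M=1$. There are deformation equivalent Calabi--Yau threefolds of Picard number one with isomorphic polarized Hodge structures which are not birational \cite{OR,BCP}, and they define constant degenerations. Our proof gives no explicit value for $M$. In particular it does not replace the explicit formulas of \cite{HS} for abelian surfaces.
\end{rem}

\begin{rem}
The hypothesis on the singularities is necessary. A fixed smooth quartic surface $f=0$ degenerates, through $f(tx_0,x_1,x_2,x_3)=0$ in suitable coordinates, to the cone over any of its plane sections. The periods are constant, and these cones are Gorenstein with trivial dualizing sheaf, but they vary in moduli.

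The hypothesis on the canonical bundle cannot be dropped either. For a stable curve of compact type, the points at which the components are attached can move without changing the limit MHS.
\end{rem}

\begin{thebibliography}{BFMT}
\bibitem[Al]{Al} V.~Alexeev, Complete moduli in the presence of semiabelian group action, Ann.\ of Math.\ 155 (2002).
\bibitem[AE]{AE} V.~Alexeev, P.~Engel, Compact moduli of K3 surfaces, Ann.\ of Math.\ 198 (2023).
\bibitem[Am]{Am} F.~Ambro, The moduli b-divisor of an lc-trivial fibration, Compos.\ Math.\ 141 (2005).
\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, Baily--Borel compactifications of period images and the b-semiampleness conjecture, arXiv:2508.19215.
\bibitem[BKT]{BKT} B.~Bakker, B.~Klingler, J.~Tsimerman, Tame topology of arithmetic quotients and algebraicity of Hodge loci, J.\ Amer.\ Math.\ Soc.\ 33 (2020).
\bibitem[Bo]{Bo} A.~Borel, Introduction aux groupes arithm\'etiques, Hermann, 1969.
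\bibitem[BCP]{BCP} L.~Borisov, A.~C\u ald\u araru, A.~Perry, Intersections of two Grassmannians in $\PR^9$, J.\ reine angew.\ Math.\ 760 (2020).
\bibitem[DT]{DT} H.~Deng, J.~Tsimerman, On the generalized toroidal completion of period mappings, arXiv:2506.10109.
\bibitem[vdD]{vdD} L.~van den Dries, Tame topology and o-minimal structures, Cambridge Univ.\ Press, 1998.
\bibitem[DM]{DM} L.~van den Dries, C.~Miller, Geometric categories and o-minimal structures, Duke Math.\ J.\ 84 (1996).
\bibitem[DJ]{DJ} P.~Du Bois, P.~Jarraud, Une propri\'et\'e de commutation au changement de base des images directes sup\'erieures du faisceau structural, C.\ R.\ Acad.\ Sci.\ Paris 279 (1974).
\bibitem[FS]{FS} R.~Friedman, F.~Scattone, Type III degenerations of K3 surfaces, Invent.\ Math.\ 83 (1986).
\bibitem[F1]{F1} O.~Fujino, Fundamental theorems for semi log canonical pairs, Algebr.\ Geom.\ 1 (2014).
\bibitem[F2]{F2} O.~Fujino, Koll\'ar-type effective freeness for quasi-log canonical pairs, Internat.\ J.\ Math.\ 27 (2016).
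\bibitem[HS]{HS} K.~Hulek, J.~Spandaw, Degenerations of abelian surfaces and Hodge structures, arXiv preprint, April 1994.
\bibitem[KU]{KU} K.~Kato, S.~Usui, Classifying spaces of degenerating polarized Hodge structures, Ann.\ of Math.\ Studies 169, 2009.
\bibitem[KN]{KN} Y.~Kawamata, Y.~Namikawa, Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties, Invent.\ Math.\ 118 (1994).
\bibitem[K1]{K1} J.~Koll\'ar, Singularities of the minimal model program, Cambridge Univ.\ Press, 2013.
\bibitem[K2]{K2} J.~Koll\'ar, Families of varieties of general type, Cambridge Univ.\ Press, 2023.
\bibitem[KX]{KX} J.~Koll\'ar, C.~Xu, Moduli of polarized Calabi--Yau pairs, Acta Math.\ Sin.\ (Engl.\ Ser.) 36 (2020).
\bibitem[NX]{NX} J.~Nicaise, C.~Xu, The essential skeleton of a degeneration of algebraic varieties, Amer.\ J.\ Math.\ 138 (2016).
\bibitem[OR]{OR} J.~C.~Ottem, J.~V.~Rennemo, A counterexample to the birational Torelli problem for Calabi--Yau threefolds, J.\ London Math.\ Soc.\ 97 (2018).
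\bibitem[Sch]{Sch} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent.\ Math.\ 22 (1973).
\bibitem[St]{St} J.~Steenbrink, Limits of Hodge structures, Invent.\ Math.\ 31 (1976).
\end{thebibliography}

\end{document}
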